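# A tensor product theorem for admissible p-adic Banach space representations

Claude

*Autonomous unpublished manuscript*

## Introduction

An irreducible admissible smooth representation of a product of two $p$-adic groups is a tensor product of irreducible representations of the factors ([Fla]). This is what gives an automorphic representation its local components. The representations in completed cohomology are admissible Banach space representations, in the sense of Schneider and Teitelbaum ([ST1], [ST2]), of a product $\prod_{v|p}G(F_v)$. Their expected description by a $p$-adic local Langlands correspondence presupposes a factorization of the same kind. But the classical proof starts from the vectors fixed by an open subgroup of one factor, and a Banach space representation usually has none.

We call a $p$-adic Lie group $G$ *reductive* if its $\mathbb Q_p$-Lie algebra $\mathfrak g$ is reductive, and we let $n(G)$ be the dimension of the flag variety of $\mathfrak g$. An admissible Banach space representation $V$ is *quasi-simple* if its locally analytic vectors are killed by an ideal of finite codimension in the centre $Z(\mathfrak g)$ of the enveloping algebra. Hecke eigenspaces are known to have this property in many cases ([DPS1], [IM]). We write $\dim V$ for the canonical dimension. Our main result is the following.

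**Theorem A:** *Let $G=G_1\times G_2$ be a product of reductive groups, and let $V$ be an absolutely irreducible quasi-simple representation of $G$ with $\dim V\ge n(G)$. After a finite extension of the coefficient field we have $V\cong V_1\hat\otimes V_2$ for absolutely irreducible quasi-simple representations $V_i$ of $G_i$, which are unique up to isomorphism.*

The prime $p$ is arbitrary, the groups may be compact, and $V$ need not be unitary or have a reduction of finite length. The number $n(G)$ is the dimension of the principal series of a quasi-split group, and it is the dimension expected of non-Eisenstein Hecke eigenspaces. We do not prove the factorization when $\dim V<n(G)$. The next two results hold in every dimension.

**Theorem B:** *The completed tensor product of absolutely irreducible quasi-simple representations of $G_1$ and $G_2$ is irreducible.*

**Theorem C:** *If $V$ is irreducible and quasi-simple, then $\mathrm{End}_H(V)$ is finite dimensional for every open subgroup $H\subseteq G$.*

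For unitary representations of products of copies of $GL_2(\mathbb Q_p)$, questions of this kind are accessible through Paškūnas' theory of blocks ([Pas], [PT]; compare the appendix of [BH]). We borrow his idea of studying a lattice through exact functors given by injective hulls. For $H=G$, Theorem C is due to Dospinescu and Schraen ([DS]) and needs no hypothesis on $Z(\mathfrak g)$.

The proof has three stages. First we attach to a module in characteristic $p$ a set of Higgs fields on the Fargues–Fontaine curve (for which compare [Fon]), and show that these are nilpotent for the reduction of a quasi-simple representation. The idea of using the algebras $D_r(H,K)$ of [ST2] at many radii to carry information into characteristic $p$ is Sorgdrager's ([Sor], see also [Din]). Our estimate for the nilpotent Higgs fields is modelled on those for the global nilpotent cone in [Lau] and [BD]. It gives the bound $\dim V\le n(G)$, asked for in [DPS2] and proved in [Sor] for forms of $GL_2$ and $p>2$. For us this bound is a tool.

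The second stage is a Schur lemma modulo $p$, valid even for endomorphisms that are defined only up to modules of smaller dimension. It is proved by a count in the spirit of Bernstein's inequality (compare [AW]). It produces a map from the dual of $V$ into a tensor product, but this map may have poles of unbounded order in the second variable. The third stage bounds these poles by an argument resembling Birkhoff factorization.

After preliminaries in section 1, the three stages occupy sections 2–3, 4–5 and 6. Theorems A and B are deduced in section 7.

**Notation:** $K/\mathbb Q_p$ is a finite extension with ring of integers $o$. A *representation* is an admissible $K$-Banach space representation, subrepresentations are closed, and irreducible means topologically irreducible. We write $X^\vee$ for the Pontrjagin dual and $X^d$ for the continuous $\mathbb Z_p$-dual. The letter $C$ denotes a complete algebraically closed field of characteristic $p$, with nontrivial real valuation $v$, valuation ring $\mathcal O_C$ and maximal ideal $\mathfrak m_C$. We enlarge $C$ freely. The letter $\kappa$ denotes positive constants, independent of the parameter $m$.

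## 1. Iwasawa algebras

Let $G$ be reductive of dimension $d$. Fix a lattice $\mathfrak L\subseteq\mathfrak g$ with $[\mathfrak L,\mathfrak L]\subseteq p^2\mathfrak L$, so small that $H=\exp\mathfrak L$ is an open subgroup of $G$. Fix a basis $\partial_1,\dots,\partial_d$ of $\mathfrak L$ and put $h_i=\exp\partial_i$, $b_i=h_i-1$. We have $[H^{p^m},H^{p^{m'}}]\subseteq H^{p^{m+m'}}$, and $x\mapsto\exp(p^mx)$ induces an $H$-equivariant isomorphism $\mathfrak L/p^m\mathfrak L\cong H^{p^m}/H^{p^{2m}}$.

Put $\Lambda=\mathbb Z_p[[H]]$ and $\Omega=\Lambda/p\Lambda$. The graded ring of $\Omega$ for its maximal ideal $\mathfrak m$ is $\mathbb F_p[T]=\mathbb F_p[T_1,\dots,T_d]$. For $0<\lambda<1$ the formula
$$w_\lambda\Big(\sum c_\alpha b^\alpha\Big)=\min_\alpha\,(v_p(c_\alpha)+\lambda|\alpha|)$$
defines a valuation on $D(H,\mathbb Q_p)$, and the graded ring of $\Lambda$ is a commutative polynomial ring in the symbols of $p,b_1,\dots,b_d$ ([ST2] Thm. 4.5). For a $\Lambda$-module $M$ we put $F^c_\lambda M=\{a\in\Lambda:w_\lambda(a)\ge c\}\cdot M$.

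The rings $\Lambda$ and $\Omega$ are Auslander regular ([Ven]). A finitely generated $\Lambda$-module $N$ of grade $c$ has dimension $d+1-c$. If $pN=0$, this is the Krull dimension of $\mathrm{gr}\,N$, and $N$ has a multiplicity. We call $N$ *pure* if all its nonzero submodules have the same dimension. We call $N\ne0$ *critical* if all its proper quotients have smaller dimension. The module $N^*=\mathrm{Ext}^c(N,\Lambda)$ is pure of grade $c$, and $N\subseteq N^{**}$ if $N$ is pure. The same holds over $\Omega$ ([Bjo]). The first part of the following lemma is Gabber's maximality principle.

**Lemma 1.1:** *i. Let $N\subseteq W$ be $\Lambda$-modules with $N$ finitely generated. Suppose that every finitely generated $N\subseteq N'\subseteq W$ is pure of dimension $\delta$, with $\dim N'/N\le\delta-2$. Then $W$ is finitely generated.*

*ii. A pure $p$-torsionfree module $L_0$ embeds into a finitely generated $p$-torsionfree module $L$ such that $L/pL$ is pure of dimension $\dim L_0/pL_0$.*

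Proof: i. We have $N'^*=N^*$ for all $N'$, hence $W\subseteq N^{**}$.

ii. If $X$ is $p$-torsionfree of grade $c$, the long exact sequence shows that $X^*$ is $p$-torsionfree and that $X^*/pX^*\subseteq\mathrm{Ext}^c_\Omega(X/pX,\Omega)$. Take $L=L_0^{**}$. ∎

Let $S$ be a critical $\Omega$-module of dimension $\delta$. We call its injective hull $J_S$ over $\Lambda$ a *$\delta$-hull*. Let $N$ be finitely generated, killed by a power of $p$, and of dimension $\le\delta$. It has a finite filtration with critical factors, and $\mathrm{Hom}(N,J_S)\neq0$ exactly when one of these factors has hull $J_S$. So $\mathrm{Hom}(N,J)=0$ for almost all $\delta$-hulls $J$, and for all of them if and only if $\dim N<\delta$. The division ring $D_S=\mathrm{Hom}(S,J_S)$ is the endomorphism ring of $S$ modulo modules of smaller dimension. Its elements are represented by maps $S'\to S$ with $0\ne S'\subseteq S$.

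The *dual lattice* $M$ of a representation $V$ is the $\mathbb Z_p$-dual of an $H$-stable unit ball. It is finitely generated over $\Lambda$ ([ST1]), and $\dim V=\dim M/pM$. The locally analytic vectors are dense in $V$, they depend exactly on $V$, and their dual is $D(H,\mathbb Q_p)\otimes_\Lambda M$ ([ST2] Thm. 7.1). In particular, subquotients of quasi-simple representations are quasi-simple. The dimension filtration of $M[1/p]$ is $G$-stable, so $M$ is pure if $V$ is irreducible.

## 2. The singular support

For $Q=\sum c_\alpha T^\alpha\in\mathbb Z_p[T]$ put $Q^{(m)}=\sum c_\alpha(h_1^{p^m}-1)^{\alpha_1}\cdots(h_d^{p^m}-1)^{\alpha_d}$. For any $\Lambda$-module $M$ and any $s>0$ we define
$$\mu_s(Q)=\liminf_{m\to\infty}\ \sup\{c:Q^{(m)}M\subseteq F^c_{s/p^m}M\}.$$
For an $\Omega$-module $N$ this equals $s\,\nu_N(Q\bmod p)$, where
$$\nu_N(f)=\liminf_{m\to\infty}\ p^{-m}\sup\{i:f^{(m)}N\subseteq\mathfrak m^iN\}.$$
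Clearly $\nu_N(T_i)\ge1$ and $\nu_N(f^p)=p\,\nu_N(f)$.

**Lemma 2.1:** *We have $\mu_s(Q+Q')\ge\min(\mu_s(Q),\mu_s(Q'))$ and $\mu_s(QQ')\ge\mu_s(Q)+\mu_s(Q')$.*

Proof: The first inequality is clear. Put $\lambda=s/p^m$, $m'=\lceil m/2\rceil$ and $\Lambda'=\mathbb Z_p[[H^{p^{m'}}]]$. Then $\lambda p^{m'}\to0$, so for large $m$ the element $h_i^{p^{m'}}-1$ has the same symbol as $b_i^{p^{m'}}$. Successive approximation gives
$$F^c_\lambda\Lambda\subseteq(\Lambda'\cap F_\lambda^{c-d\lambda p^{m'}}\Lambda)\cdot\Lambda .$$
Modulo the augmentation ideal of $H^{p^{m+m'}}$, the element $Q^{(m)}$ commutes with $\Lambda'$, and $(QQ')^{(m)}\equiv Q^{(m)}Q'^{(m)}$. The minimum of $w_\lambda$ on this ideal tends to infinity with $m$. The second inequality follows. ∎

We use the following facts about the Fargues–Fontaine curve $X$ of $C$ ([FF], [FS] II.2).

- Its closed points correspond to untilts of $C$ and have degree one.
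- $H^0(\mathcal O(k))=B^{\varphi=p^k}$, which is $\mathbb Q_p$ for $k=0$. The map $\log[\cdot]$ identifies $1+\mathfrak m_C$ with $B^{\varphi=p}$. For $k\geq1$ a nonzero element of $B^{\varphi=p^k}$ is a product of $k$ elements of $B^{\varphi=p}$, which are unique up to order and $\mathbb Q_p^\times$.
- Vector bundles are sums of stable bundles $\mathcal O(r)$, $r\in\mathbb Q$. For $r\ge0$ we have $H^0(\mathcal O(r))\ne0$ and $H^1(\mathcal O(r))=0$. Sections of coherent sheaves are functorially $\mathbb Q_p$-Banach spaces.
- $H^0(\mathcal O(1/h))$ is, functorially in perfectoid $C$-algebras, the perfection of the one dimensional formal group with $[p](x)=x^{p^h}$.

Let $\mathcal X(C)=\mathrm{Hom}_{\mathbb Z_p}(\mathfrak L,1+\mathfrak m_C)$, with coordinates $T_i(\xi)=\xi(\partial_i)-1$. Through $\log[\cdot]$ we view $\xi\in\mathcal X(C)$ as a section of $\mathfrak g^*\otimes\mathcal O(1)$. We call $\xi$ *nilpotent* if $P(\xi)=0$ for all homogeneous $P\in S(\mathfrak g)^{\mathfrak g}$ of positive degree. Let $\rho(\xi)$ be the rank of the matrix $(\log[\xi([\partial_i,\partial_j])])$. It is the dimension of the coadjoint orbit of $\xi$ at the generic point of $X$, so $\rho(\xi)\le2n(G)$.

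**Definition:** *The singular support $SS(N)$ of an $\Omega$-module $N$ consists of all $\xi\in\mathcal X(C)$, for all $C$, such that $v(f(\xi))\ge\nu_N(f)$ for every $f\in\mathbb F_p[T]$. We call $N$ nilpotent if all these $\xi$ are nilpotent.*

Nilpotence passes from $N$ to any $N'$ with $\nu_{N'}\ge\nu_N$. This covers quotients of sums of copies of $N$. It also covers submodules with $N'\cap\mathfrak m^iN\subseteq\mathfrak m^{i-c}N'$ for a fixed $c$, and hence all submodules if $N$ is finitely generated. We let $\mathcal N$ be the category of finitely generated $\Lambda$-modules which have a finite filtration by nilpotent $\Omega$-modules. It is closed under subquotients and extensions.

In the rest of this section $H'$ is trivial or a second group like $H$, and $M$ is a finitely generated $p$-torsionfree $\mathbb Z_p[[H\times H']]$-module. Giving the variables of $H'$ the weight $\lambda'$ defines a valuation $w_{\lambda,\lambda'}$. A fixed presentation induces a quotient valuation on $M[1/p]$. The next lemma refines an argument in the proof of [ST2] Thm. 4.11.

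**Lemma 2.2:** *Let $\lambda$ be sufficiently small. An element $x\in M$ lies in $F^c_\lambda M$ if and only if $w_{\lambda,\lambda'}(x)\ge c$ for all small $\lambda'>0$. In particular $pM\cap F^c_\lambda M=pF^{c-1}_\lambda M$.*

Proof: Write $M=E/R$ with $E$ free. The leading form of an element $\sum c\,b^\alpha b'^\beta e_k$ of $E/pE$ is its part with $(|\alpha|,|\beta|)$ lexicographically minimal. The leading forms of the reductions of elements of $R$ span a bigraded submodule $I$ of a free $\mathbb F_p[T,T']$-module. Choose $r_1,\dots,r_l\in R$ whose leading forms generate $I$. Choose monomials forming a basis of a complement of $I$, and let $U\subseteq E$ consist of all series in these monomials. Since $M$ is $p$-torsionfree, $U\cap R=0$.

If $\lambda$ and $\lambda'/\lambda$ are small, the $w_{\lambda,\lambda'}$-symbol of each $r_i$ is its leading form. By successive approximation, every $x\in E$ is then congruent modulo $R$ to some $u\in U$ with $w_{\lambda,\lambda'}(u)\ge w_{\lambda,\lambda'}(x)$. So $U\to M$ is bijective and isometric for all these weights. Now let $\lambda'\to0$. ∎

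**Proposition 2.3:** *If an ideal of finite codimension in $Z(\mathfrak g)$ kills $D(H\times H',\mathbb Q_p)\otimes M$, then $M/pM$ is a nilpotent $\Omega$-module.*

Proof: Form $\mu_s$ for $M$ and $\nu$ for $M/pM$. By the definitions and Lemma 2.2,
$$\min(1,s\nu(\bar Q))\le\mu_s(Q)\le s\nu(\bar Q),\qquad\mu_s(pQ)=1+\mu_s(Q).\tag{1}$$
Let $\varphi(T_i)=(1+T_i)^p-1$. Then $(\varphi Q)^{(m)}=Q^{(m+1)}$, and so $\mu_s(\varphi Q)=\mu_{ps}(Q)$. Hence $\mu_s$ extends to $\mathbb Z_p[(1+T_i)^{1/p^\infty}]$. By continuity it extends to the $p$-adic completion, which is the ring of Witt vectors of $\mathbb F_p[T^{1/p^\infty}]$. Lemma 2.1 and (1) remain valid there.

From $[a]=[a^{1/p^k}]^{p^k}$ we get $\mu_s([a])\ge\min(p^k,s\nu(a))$ for all $k$, so $\mu_s([a])=s\nu(a)$. For $Q=\sum[a_j]p^j$ it follows that
$$\mu_s(Q)=\min_j\,(j+s\nu(a_j))\tag{2}$$
whenever the finite numbers on the right are distinct. This excludes only countably many $s$.

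Let $P$ be a homogeneous invariant of degree $e>0$. Replacing $P$ by a multiple of a power, we may assume that it is the symbol of an element $z$ of the given ideal, and that it has integral coefficients in the $\partial_i$. Put $Q_k=\varphi^kP(T)$, and choose $s$ such that (2) holds for all $Q_k$. Let $\lambda=s/p^m$. There are constants independent of $k$ and $m$ with $w_\lambda(p^m\partial_i)\ge-\kappa$ and, for large $k$,
$$w_\lambda\big(p^{-k}(h_i^{p^{m+k}}-1)-p^m\partial_i\big)\ge k-\kappa.$$
Hence $w_\lambda(Q_k^{(m)}-p^{(m+k)e}z)\ge k(e+1)-\kappa$ for $m\ge k$. The element $z$ kills the image of $M$ in each $w_{\lambda,\lambda'}$-completion of $M[1/p]$. So Lemma 2.2 gives $\mu_s(Q_k)\ge k(e+1)-\kappa$.

Let $\xi\in SS(M/pM)$, and evaluate $Q_k$ at $T_i=[\xi(\partial_i)]-1$. By (2), $p^{-ke}Q_k(\xi)$ tends to zero for the Gauss valuation $\sum[c_j]p^j\mapsto\min(j+sv(c_j))$ of $B$. But its limit is $P(\xi)$. ∎

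## 3. The nilpotent cone

We call $y_1,\dots,y_\delta\in C$ *independent* if they have a common valuation $e>0$ and $v(f(y))=e\cdot\mathrm{ord}(f)$ for all $f\in\mathbb F_p[Y_1,\dots,Y_\delta]$. Here $\mathrm{ord}$ is the order at the origin.

**Proposition 3.1:** *If $\xi$ is nilpotent and $\mathbb F_p[T(\xi)]$ contains $\delta$ independent elements, then $2\delta\le\rho(\xi)$.*

Proof: *Step 1.* Put $\rho=\rho(\xi)$. At the generic point of $X$, the section $\xi$ lies in a geometric nilpotent orbit $O$ of dimension $\rho$. This orbit is defined over $\mathbb Q_p$, because $\mathbb Q_p$ is algebraically closed in the function field of $X$. Attach to each point of $O$ its Jacobson–Morozov parabolic, viewed through a Plücker embedding as a point of some $\mathbb P(E)$. The closure $Z\subseteq\mathbb P(E)\times\mathfrak g^*$ of the graph is smooth and is stable under scaling in $\mathfrak g^*$. The symplectic form of $O$ has weight one for this scaling, and it extends to a regular form $\omega$ on $Z$ ([Pan]).

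Let $\Phi$ be a finite family of bihomogeneous generators of the ideal of the cone over $Z$ in $E\oplus\mathfrak g^*$. Since $X$ is a regular curve, $\xi$ lifts to a section $\sigma=(\zeta,\xi)$ of a bundle $\mathcal W=E(k)\oplus\mathfrak g^*(1)$, with $\zeta$ nowhere zero and $\Phi(\sigma)=0$. Let $\mathcal T\subseteq\mathcal W$ be the kernel of $d\Phi_\sigma$.

The bundle $\mathcal T$ is generically generated by global sections, namely by $\zeta$ and the action of $\mathfrak g$. So its slopes are $\ge0$. The form $\omega^{\rho/2}$ gives a nonzero map $\det(\mathcal T/\mathcal O\zeta)\to\mathcal O(\rho/2)$. Therefore $g:=\deg\mathcal T\le\rho/2$. We will show that $\delta\le g$.

*Step 2.* Enlarge $C$ so that its residue field has cardinality $>2^{\aleph_0}$, and so that it contains an element $\varpi$ with $y_1,\dots,y_\delta,\varpi$ independent. Choose distinct points $x_1,\dots,x_g\in X$ which come from untilts of the completed algebraic closure of $\mathbb F_p((\varpi))$.

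Put $\mathcal T_0=\mathcal T$. Suppose that $\mathcal T_{i-1}$ has slopes $\ge0$ and positive degree. Choose a summand $\mathcal O(r)$ with $r>0$, and a coordinate of $E\oplus\mathfrak g^*$ whose value $\ell_i$ at $x_i$ is nonzero on this summand. Let $\mathcal T_i$ be the kernel of $\ell_i$ on $\mathcal T_{i-1}$. Every nonzero quotient bundle of $\mathcal O(r)$ has degree $\ge1$, so $\mathcal T_i$ again has slopes $\ge0$. Thus $\mathcal T_g$ is trivial.

Now $\Psi=(\Phi,\ell_1,\dots,\ell_g)$ is a polynomial map from $H^0(\mathcal W)$ to a Banach space. Its derivative at $\sigma$ comes from a map of coherent sheaves with kernel $\mathcal T_g$. So the derivative has finite dimensional kernel, and it has closed image because $H^1(\mathcal T_g)=0$. Together with a projection onto this kernel, $\Psi$ is therefore injective near $\sigma$. Hence, near $\sigma$, the fibre of $\Psi$ has at most $2^{\aleph_0}$ points.

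*Step 3.* Write $\ell_i(\sigma)=c_i^\sharp$ with $c_i\in C$. Let $C_1$ be the closed algebraically closed subfield generated by $\varpi,c_1,\dots,c_g$. Factor the nonzero coordinates of $\sigma$ of positive degree into elements $\log[1+a_j]$. If all $a_j$ lie in $C_1$, then so do the $y_i$, and Abhyankar's inequality gives $\delta+1\le g+1$.

Otherwise, let $j$ be the last index such that $a_j$ does not lie in the closed algebraically closed field $C_2$ generated by $C_1,a_1,\dots,a_{j-1}$. All the $a_i$ then lie in the closed algebraically closed field $C_3$ generated by $C_2$ and $a_j$. For small $\alpha\in C$, the substitution $a_j\mapsto a_j+\alpha$ is an isometric $C_2$-embedding of $C_2(a_j)$ into $C$. By continuity of roots it extends to $C_3$ in such a way that the images of all the $a_i$ tend to $a_i$ as $\alpha\to0$.

The images $\sigma_\alpha$ of $\sigma$ tend to $\sigma$ and satisfy $\Psi(\sigma_\alpha)=\Psi(\sigma)$. By unique factorization, at most $2^{\aleph_0}$ values of $\alpha$ give the same $\sigma_\alpha$. This contradicts Step 2. ∎

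**Corollary 3.2:** *For any nilpotent $\Omega$-module $N$, the ring $\mathbb F_p[T]/\mathrm{Ann}(\mathrm{gr}\,N)$ has dimension $\le n(G)$. In particular, modules in $\mathcal N$ and quasi-simple representations have dimension $\le n(G)$.*

Proof: Suppose that $T_1,\dots,T_\delta$ are algebraically independent modulo the annihilator. Then $\nu_N=\mathrm{ord}$ on $\mathbb F_p[T_1,\dots,T_\delta]$. The seminorm $p^{-\nu_N}$ is power multiplicative, so it is the maximum of the multiplicative seminorms below it ([Ber] Thm. 1.3.1). Apply this to products of finitely many polynomials and use the compactness of the spectrum. We obtain $\xi\in SS(N)$ with $T_1(\xi),\dots,T_\delta(\xi)$ independent, and Prop. 3.1 applies. ∎

## 4. Interpolation on an orbit

We will show that $\rho(\xi)$ measures how many points of the $H$-orbit of $\xi$ can be separated with small denominators. We start with one variable.

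**Lemma 4.1:** *Let $x_1,\dots,x_l\in C$ have valuation $\ge1$, and let $1\le t_0\in v(C)$. Suppose that, for $1\le t\le t_0$, no disc $\{v(x-x')\ge t\}$ contains more than $\kappa l/t$ of these points. Then for any $g\in\mathcal O_C[x^{1/p^\infty}]$ there are an index $a$ and an element $x'$ with*
$$v(x'-x_a)\ge t_0,\qquad v(g(x'))\le(1+\kappa\log t_0)\,v(g(0)).$$

Proof: We may assume that $g$ is a polynomial. It suffices to bound the average over $a$ of the minimum of $v(g)$ on the disc $v(x-x_a)\ge t_0$. This average is additive in $g$. Constants and factors $1-\beta x$ with $\beta\in\mathcal O_C$ are harmless. For a factor $x-\alpha$ with $\alpha\in\mathcal O_C$ we average $\min(t_0,v(x_a-\alpha))$. The result is $v(\alpha)$ if $v(\alpha)<1$, and at most $1+\int_1^{t_0}\kappa\,dt/t$ otherwise. ∎

Now let $(C_m)$ be a sequence of fields with value group $\mathbb R$, and fix a nonprincipal ultrafilter. The words "limit" and "almost all $m$" will refer to it. Let $C$ be the ultraproduct, that is, the bounded sequences modulo those with limit zero.

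We write $\mathcal Y=(1+\mathfrak m_C)^\rho=H^0(\mathcal O(1)^\rho)$ additively, and use the same notation over $C_m$. Let $\mathbb B_s$ be the subgroup on which all coordinates $T_i$ have valuation $\ge p^s$, so that $p\mathbb B_s=\mathbb B_{s+1}$. Let $u_s(f,\eta)$ be the minimum of $v(f)$ on $\eta+\mathbb B_s$.

**Lemma 4.2:** *Let $\xi_{1,m},\dots,\xi_{\rho,m}\in\mathcal Y(C_m)$ have limits $\xi_i\in\mathcal Y(C)$ which are generically linearly independent on $X$. There are $s_0$ and $\kappa$ with the following property. For each integer $s\ge s_0$ and almost all $m$, every $f\in\mathcal O_{C_m}[T_1,\dots,T_\rho]$ satisfies*
$$\min_{y\in\mathbb Z_p^\rho}u_s\Big(f,\sum y_i\xi_{i,m}\Big)\le(\kappa s)^\rho\,u_{s_0}(f,0).$$

Proof: Choose bundles $\bigoplus\mathcal O\xi_i=\mathcal E_0\subset\dots\subset\mathcal E_\rho=\mathcal O(1)^\rho$ with successive quotients of length one. Their slopes are $\ge0$. Let $\theta_i$ be the projection onto $\mathcal E_i/\mathcal E_{i-1}$, and put $h=\rho+1$.

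There is a map $\iota_i:\mathcal O(1/h)\to\mathcal E_i$ with $\theta_i\iota_i\ne0$. Indeed, let $\mathcal E^+$ be the part of positive slope in $\mathcal E_{i-1}$. The sheaf $\mathcal E_i/\mathcal E^+$ has degree one, so it receives a nonzero map from $\mathcal O(1/h)$. This map lifts to $\mathcal E_i$, since the slopes of $\mathcal E^+$ exceed $1/h$. It cannot land in the trivial bundle $\mathcal E_{i-1}/\mathcal E^+$.

The kernel of $\theta_i\iota_i$ is $\mathcal O^h$. On sections, $\theta_i\iota_i$ is therefore an open surjection with kernel $\mathbb Q_p^h$.

Let $\mathbb D=\{v(x)\ge2\}\subset\mathfrak m_C=H^0(\mathcal O(1/h))$. Choose a ball $\mathbb B^{(0)}\subseteq\mathbb B_1$ which meets $H^0(\mathcal E_0)$ inside $\sum\mathbb Z_p\xi_i$. Inductively, scale $\iota_i$ by a power of $p$ so that $\iota_i\mathbb D\subseteq\mathbb B^{(i-1)}$. Then choose a ball $\mathbb B^{(i)}\subseteq\mathbb B^{(i-1)}$ with $\theta_i(H^0(\mathcal E_i)\cap\mathbb B^{(i)})\subseteq\theta_i\iota_i\mathbb D$. Define $s_0$ by $\mathbb B^{(\rho)}=\mathbb B_{s_0}$.

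It suffices to treat an arbitrary sequence $f_m$ with $0<u_{s_0}(f_m,0)<\infty$. For $\eta\in\mathcal Y(C)$ with lifts $\eta_m$, put
$$U(\eta)=\lim u_s(f_m,\eta_m)/u_{s_0}(f_m,0).$$
Some $\eta\in\mathbb B^{(\rho)}$ has $U(\eta)\le1$. So it is enough to pass from any $\eta\in H^0(\mathcal E_i)\cap\mathbb B^{(i)}$ to some $\eta'\in H^0(\mathcal E_{i-1})\cap\mathbb B^{(i-1)}$ with $U(\eta')\le\kappa sU(\eta)$.

The $x\in\mathbb D$ with $\theta_i(\eta+\iota_ix)=0$ form a coset of a lattice $\Gamma\cong\mathbb Z_p^h$, and $\Gamma\cap p^j\mathbb D=p^j\Gamma$. Take representatives $x_a$ modulo $p^s\Gamma$. For almost all $m$, their lifts satisfy the hypothesis of Lemma 4.1, with $t_0=2p^{hs}$ and a constant depending only on $p$ and $h$.

The coordinates of $\iota_i$ are series in $x^{1/p^\infty}$ with integral coefficients. Approximate them on $\mathbb D$ modulo $\mathbb B_{s+1}$ by polynomials without constant term, and lift these to maps $\iota_m$ over $C_m$. Choose $\eta'_m\in\eta_m+\mathbb B_s$ at which $u_s(f_m,\eta_m)$ is attained, and apply Lemma 4.1 to $g(x)=f_m(\eta'_m+\iota_m(x))$. Since $\iota_i(p^s\mathbb D)\subseteq\mathbb B_{s+1}$, we obtain $U(\eta+\iota_ix_a)\le\kappa sU(\eta)$ for some $a$. ∎

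**Proposition 4.3:** *Let $z_m\in\mathcal X(C_m)$ have limit $\xi\in\mathcal X(C)$. Put $\rho=\rho(\xi)$ and let $\epsilon>0$. There is a $\kappa$ with the following property. For almost all $m$ and all integers $k\ge1$, there are at least $k^\rho/\rho!$ points $z^i$ in the $H$-orbit of $z_m$, and polynomials $f_i\in\mathcal O_{C_m}[T]$, such that $f_i(z^j)=\eta\,\delta_{ij}$ for a scalar $\eta$ with $v(\eta)\le\kappa k^{1+\epsilon}$.*

Proof: Choose a nonzero $\rho\times\rho$ minor of the matrix defining $\rho(\xi)$. Its columns define a coordinate projection $\pi:\mathcal X\to\mathcal Y$. Its rows give elements $\xi_{i,m}=\pi(z_m\circ\mathrm{ad}\,\partial_i)$, to which Lemma 4.2 applies. Write $z^g=\pi(z_m\circ\mathrm{Ad}\,g)$.

Define $\epsilon'$ by $(1-\epsilon')(1+\epsilon)=1$. Choose $s>s_0$ with $(\kappa s)^\rho\le p^{\epsilon'(s-s_0)}$. Choose $j_0$ such that $p^{j_0}v(T_i(\xi))>p^s$ for all $i$. For $g\in H^{p^{j_0}}$, $j\ge j_0$ and $y\in\mathfrak L$ we then have
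$$z^{g\exp(p^jy)}\equiv z^g+p^j\pi(z_m\circ\mathrm{ad}\,y)\mod\mathbb B_{j+s}.$$
Lemma 4.2, applied to $f(z^g+p^j\,\cdot)$, therefore gives $g'\in H^{p^{j_0}}$ with
$$u_{j+s}(f,z^{g'})\le p^{\epsilon'(s-s_0)}u_{j+s_0}(f,z^g).$$

Let $f$ be an integral polynomial on $\mathcal Y$ of degree $\le k$ which has a unit coefficient. Then $u_{j_0+s_0}(f,\pi z_m)\le p^{j_0+s_0}k$. Apply the last inequality $l$ times, where $l$ is minimal with $p^{(1-\epsilon')l(s-s_0)}>k$. With $j=j_0+s_0+l(s-s_0)$ we find $g$ such that $u_j(f,z^g)<p^j$. Hence $v(f(z^g))<p^j\le\kappa k^{1+\epsilon}$.

The polynomials of degree $\le k$ form a space of dimension $\ge k^\rho/\rho!$. Choose that many points in the compact set $\{z^g\}$ so that the absolute value of the interpolation determinant is maximal. The corresponding Lagrange polynomials take integral values on this set. By what we have just shown, their coefficients have valuation $\ge-\kappa k^{1+\epsilon}$. ∎

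The *exponent* of an $\mathcal O_C$-module $Y$ is $\inf\{v(c):cY=0\}$. Let $W$ be an $\mathcal O_C[T]$-module which is finitely presented over $\mathcal O_C$ and on which the $T_i$ are nilpotent. For a point $z$ over an extension $C'$, let $H(W,z)$ be the total Koszul homology of $T-z$ on $W\otimes\mathcal O_{C'}$.

**Lemma 4.4:** *i. Let $y_1,\dots,y_\delta\in\mathcal O_C[T]$, and suppose that $W/yW$ has finite exponent $e>0$. Then there is a point $z$ such that the $v(y_i(z))$ and the exponent of $H(W,z)$ are all $\ge\kappa e$. Here $\kappa$ depends only on $d$ and $\delta$.*

*ii. Let $z^1,\dots,z^l\in\mathfrak m_C^d$ and $f_i\in\mathcal O_C[T]$ satisfy $f_i(z^j)=\eta\,\delta_{ij}$, and suppose that $\eta^{2d+1}H(W,z^i)\ne0$ for all $i$. Then $W$ needs at least $l/2^d$ generators over $\mathcal O_C$.*

Proof: i. On the closed unit polydisc with coordinate $z$, the sheaf $\mathcal O^{\circ\circ}$ of functions of norm $<1$ has no higher cohomology ([vdP] Thm. 3.15). So the Koszul complex of $(y,T-z)$ on $W\otimes\mathcal O^{\circ\circ}$ has $(W/yW)\otimes\mathfrak m_C$ among its hypercohomology groups. By the spectral sequence, some stalk of its homology on the adic polydisc has exponent $\ge e/(d+\delta+2)$.

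The complex becomes acyclic over $C$. So this exponent does not change if the stalk is replaced by the valuation ring of the completed residue field. The resulting homology is killed by the $y_i(z)$, and it is built from at most $2^\delta$ subquotients of $H(W,z)$.

ii. Put $\Phi=\sum_if_i^2\cdot(T-z^i)$, a $d$-tuple of polynomials. Then $\Phi=U_i\cdot(T-z^i)$ for matrices $U_i$ with $\det U_i(z^i)=\eta^{2d}$. The exterior powers of $U_i$ and their duals give $\mathcal O_C[T]$-linear maps
$$\alpha_i:H_*(\Phi;W)\to H(W,z^i),\qquad\beta_i:H(W,z^i)\to H_*(\Phi;W)$$
with $\alpha_i\beta_i=\eta^{2d}$. For $j\ne i$, multiplication by $f_i$ shows that $\eta\alpha_j\beta_i=0$. Hence $\bigoplus_i\eta^{2d+1}H(W,z^i)$ is a subquotient of $W^{2^d}$, and it needs at least $l$ generators. Over a valuation ring, a finitely generated subquotient needs no more generators than the module itself. ∎

## 5. Schur's lemma

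Put $q=p^m$. For a finitely generated $\Omega$-module $N$, the group $H^{q^2}$ acts trivially on
$$N_m=(N/\mathfrak m^{q^2}N)\otimes\mathcal O_C.$$
So $N_m$ is a module over $\mathcal O_C[[\mathfrak L]]=\mathcal O_C[[T]]$ through $T_i\mapsto T_i^{(m)}$, and $H$ acts on it semilinearly with respect to $\mathrm{Ad}$.

Let $y_1,\dots,y_\delta\in\mathbb F_p[T]$ be algebraically independent forms of the same degree $e$. Suppose that $\mathrm{gr}\,N$ is finitely generated of rank $r$ over $\mathbb F_p[y]$. Fix independent elements $\tau_1,\dots,\tau_\delta\in C$ of valuation $e$.

**Lemma 5.1:** *There is a $\kappa$ with the following property. For large $m$, and scalars with $v(\eta)=\kappa$ and $v(\varepsilon)=q-\kappa$, there are maps in both directions between $N_m/(y-\tau,\varepsilon)N_m$ and $(\mathcal O_C/\varepsilon)^{rq^\delta}$ whose two composites are multiplication by $\eta$.*

Proof: Let $Y_i$ act on $\bar N=N/\mathfrak m^{q^2}N$ by $y_i^{(m)}$, and on $\mathrm{gr}\,N$ by $y_i^q$. Divide all degrees by $q$. A fixed graded free resolution of $\mathrm{gr}\,N$ over $\mathbb F_p[y]$ is also a free resolution $P_2\to P_1\to P_0$ over $\mathbb F_p[Y]$. Its bases then have degrees in $[0,\kappa]$, and $\mathrm{gr}\,N$ has rank $rq^\delta$.

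Now $\mathrm{gr}\,\bar N$ agrees with $\mathrm{gr}\,N$ in degrees $<q$. By successive approximation, the differentials therefore lift to filtered maps $d_1,d_2$ with
$$\bar N=P_0/(d_1P_1+P_0^{\ge q}),\qquad d_1d_2P_2\subseteq P_0^{\ge q}.$$

Substitute $Y=\tau$ to obtain free $\mathcal O_C$-modules $L_i$. Dividing each basis vector by a scalar whose valuation is its degree gives lattices $L_i\subseteq L_i'\subseteq\eta^{-1}L_i$. The $d_i$ preserve these lattices. Since the $\tau_i$ are independent, the reduction of $L_2'\to L_1'\to L_0'$ is exact, with cokernel of dimension $rq^\delta$. Also $d_1d_2L_2'\subseteq\varepsilon L_0'$.

It follows that $L_0'/(d_1L_1'+\varepsilon L_0')$ is free of rank $rq^\delta$ over $\mathcal O_C/\varepsilon$. The module in the assertion is $L_0/(d_1L_1+\varepsilon L_0)$. The two maps are induced by the inclusion and by multiplication with $\eta$. ∎

**Theorem 5.2:** *If $S$ is a nilpotent critical $\Omega$-module, then $D_S$ is a finite field.*

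Proof: Let $\delta=\dim S$. We may assume that $\delta\ge1$. If a finite field $\mathbb F$ embeds into $D_S$, then $S\otimes\mathbb F$ splits into $[\mathbb F:\mathbb F_p]$ nonzero summands modulo smaller modules. So this degree is at most the multiplicity of $S$. An algebraic division algebra over $\mathbb F_p$ is commutative, by Jacobson's theorem. It therefore suffices to exclude a transcendental element $t:S'\to S$. Let $\iota:S'\to S$ be the inclusion.

*Step 1.* We claim that, for all field valued points $(a:b)$ of $\mathbb P^1_{\mathbb F_p}$ and all $i\geq1$, the cokernel of $at-b\iota$ from $S'/\mathfrak m^iS'$ to $S/\mathfrak m^iS$ has dimension $\le\kappa i^{\delta-1}$.

For a single point over a finite field $\mathbb F$, such a bound holds because $at-b$ is invertible in $\mathbb F(t)\subseteq\mathbb F\otimes D_S$. On each affine chart, apply generic freeness to the graded module of the universal cokernel. It shows that, outside finitely many closed points, the function of $i$ in question is independent of the point. This proves the claim.

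*Step 2.* Choose $y$ by Noether normalization for $\mathrm{gr}\,S$. The module $\mathrm{gr}\,S'$ has the same support and the same multiplicity, and hence the same rank over $\mathbb F_p[y]$. Through the maps of Lemma 5.1, $t$ and $\iota$ give two square matrices over $\mathcal O_C/\varepsilon$. Lift them to $\mathcal O_C$, and choose $(a:b)\in\mathbb P^1(\mathcal O_C)$ at which the corresponding pencil is singular. Put
$$W_m=\mathrm{coker}(at-b\iota:S'_m\to S_m).$$
A primitive linear form which kills the image of the singular matrix shows that $W_m/(y-\tau)W_m$ has exponent $\ge q-3\kappa$. By Step 1, $W_m$ is generated over $\mathcal O_C$ by $O(q^{2\delta-2})$ elements.

Lemma 4.4.i gives a constant $c>0$ and points $z_m\in\mathcal X(C_m)$ such that the $v(y_i(z_m)-\tau_i)$ and the exponent of $H(W_m,z_m)$ are $\ge cq$. Let $\xi$ be the limit of the $z_m$.

*Step 3.* Suppose that $\nu_S(f)>l+d$ for an integer $l\ge1$. For large $m$ we then have $fS_m\subseteq(T)^lS_m$. As $(T)^qS_m=0$, the scalar $f(z_m)^{\lceil q/l\rceil}$ kills $H(W_m,z_m)$. Hence $v(f(\xi))\ge cl$.

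Applying this to the $p$-powers of an arbitrary $f$ gives $v(f(\xi))\ge c\,\nu_S(f)$. So, after rescaling the valuation, $\xi$ lies in $SS(S)$, and it is nilpotent. Since $y(\xi)=\tau$, Prop. 3.1 gives $\rho(\xi)\ge2\delta$.

We have $H(W_m,z)=\mathrm{Tor}_*^{\mathcal O_{C_m}[[\mathfrak L]]}(W_m\otimes\mathcal O_{C_m},z)$. So this module is, up to isomorphism, the same at all points of the $H$-orbit of $z_m$. Apply Prop. 4.3 with $k$ a small multiple of $q^{1/(1+\epsilon)}$, and then Lemma 4.4.ii. For almost all $m$, the module $W_m$ needs at least $\kappa q^{2\delta/(1+\epsilon)}$ generators. For small $\epsilon$ this contradicts Step 2. ∎

By dévissage we obtain the form in which the theorem will be used.

**Corollary 5.3:** *Let $N\in\mathcal N$ have dimension $\le\delta$. Then $\mathrm{Hom}(N,J)$ is finite for every $\delta$-hull $J$. So is $\mathrm{Hom}(N,N')$ for every pure module $N'$ of dimension $\delta$ which is killed by a power of $p$.*

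Proof of Theorem C: We may shrink $H$. The dual lattice $M$ is pure, so it embeds into a module $L$ as in Lemma 1.1.ii. The compact module $\mathrm{Hom}_\Lambda(M,L)$ embeds, modulo $p$, into $\mathrm{Hom}(M/pM,L/pL)$. The latter is finite by Prop. 2.3 and Cor. 5.3. Hence $\mathrm{Hom}_\Lambda(M,L)$ is finitely generated over $\mathbb Z_p$. ∎

## 6. Bounding the poles

From now on $G=G_1\times G_2$ and $H=H_1\times H_2$. We write $\Lambda_i,\Omega_i,\mathfrak m_i,\mathcal N_i,n_i$ for the objects attached to $G_i$, and $\mathfrak n$ for the maximal ideal of $\Lambda_1$. For an injective $\Lambda_2$-module $J$ and a finitely generated $\Lambda$-module $Y$, we define a compact $\Lambda_1$-module
$$F_J(Y)=\varprojlim_i\ \mathrm{Hom}_{\Lambda_2}(Y/\mathfrak n^iY,J)^\vee.$$
The functor $F_J$ is right exact, and it is exact on modules killed by a power of $\mathfrak n$. Hence $F_J(Y)/\mathfrak n^iF_J(Y)=F_J(Y/\mathfrak n^iY)$. By Lemma 2.2, $F_J$ preserves $p$-torsionfreeness.

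In this section $M$ is the dual lattice of a quasi-simple representation $V$ of dimension $n_1+n_2$, and $\bar M=M/pM$. By Prop. 2.3, $\bar M$ is nilpotent over $\Omega_1$ and over $\Omega_2$. An element of $\Omega_1$ which kills $\bar M/\mathfrak m_1^i\bar M$ also kills $F_J(\bar M)/\mathfrak m_1^iF_J(\bar M)$. So every $F_J(\bar M)$ is nilpotent over $\Omega_1$.

Let $Y=\bigoplus Y^i$ be the graded module of $\bar M$ for the $\mathfrak m_1$-adic filtration. It is finitely generated over $\Omega_2[T]$. Each $Y^i$ is a quotient of a finite sum of copies of $Y^0\in\mathcal N_2$, and $\mathrm{gr}\,F_J(\bar M)=\bigoplus F_J(Y^i)$.

Let $J_1,\dots,J_l$ be the $n_2$-hulls which receive a nonzero map from $Y^0$, and write $F_j=F_{J_j}$. By Cor. 5.3 and Nakayama's lemma, the $F_j(M)$ are finitely generated over $\Lambda_1$.

**Lemma 6.1:** *One of the $F_j(\bar M)$ has dimension $n_1$.*

Proof: Let $Y'\subseteq Y$ be, in each degree, the largest submodule of dimension $<n_2$. It is a quotient of $N\otimes\mathbb F_p[T]/\mathrm{Ann}(Y)$ for some $N$ of dimension $<n_2$. The second factor has dimension $\le n_1$, by Cor. 3.2.

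The common annihilator $\mathfrak b$ of the $\mathrm{gr}\,F_j(\bar M)$ kills $Y/Y'$. So $Y/Y'$ is a quotient of $Y^0\otimes\mathbb F_p[T]/\mathfrak b$. If the assertion failed, $\bar M/(\mathfrak m_1^i\bar M+\mathfrak m_2^i\bar M)$ would therefore have length $O(i^{n_1+n_2-1})$. This contradicts $\dim\bar M=n_1+n_2$. ∎

The $(n_2-1)$-hulls play the role of prime divisors. We now show that along each of them $M$ is a product of copies of the $F_j(M)$, up to a finitely generated error.

**Proposition 6.2:** *For each $(n_2-1)$-hull $J$ there are sets $I_j$ and a continuous $\Lambda_1$-linear map*
$$\theta:F_J(M)\to\prod_jF_j(M)^{I_j}$$
*which, modulo any $p^a$, has kernel in $\mathcal N_1$ and finitely generated cokernel. For almost all $J$ it is bijective.*

Proof: Choose a critical $S_j\subseteq J_j$ lying in $\mathcal N_2$. Replace it by the sum of the images of the finitely many maps $S_j\to J_j$. Then $\mathrm{Hom}(S_j,J_j)=\mathrm{End}(S_j)$ is a finite field. Let $I_j$ be a basis of $\mathrm{Hom}(S_j,J)$ over this field, and extend its elements to $J_j$. This gives a map
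$$\tilde J=\bigoplus_jJ_j^{(I_j)}\longrightarrow J,$$
and so a natural transformation $\theta:F_J\to F_{\tilde J}=\prod F_j^{I_j}$.

By construction $\theta$ is bijective on the $S_j$. If $N\in\mathcal N_2$ has dimension $<n_2$, then $F_{\tilde J}(N)=0$. Moreover $F_J(N)$ is finite by Cor. 5.3, and it vanishes for almost all $J$. Now let $N$ be any subquotient of a finite sum of copies of $Y^0$. By the snake lemma, $\theta_N$ has finite kernel and cokernel, and it is bijective for almost all $J$.

This applies to the total Koszul homology $H_*(T;Y)$, which is finitely generated over $\Omega_2$. So the two term complex
$$\mathrm{gr}\,F_J(\bar M)\to\mathrm{gr}\,F_{\tilde J}(\bar M)$$
has finite Koszul homology, and for almost all $J$ this homology vanishes. By the graded Nakayama lemma, its cokernel is finitely generated over $\mathbb F_p[T]$. The cokernel then has finite Koszul homology, and so the kernel is finitely generated as well. Both vanish for almost all $J$.

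By completeness, the kernel and cokernel of $\theta_{\bar M}$ are finitely generated, and the filtration induced on the kernel is good. The kernel therefore inherits nilpotence from $F_J(\bar M)$. The assertions modulo $p^a$ follow, because both sides are $p$-torsionfree. ∎

**Proposition 6.3:** *Let $N$ be a pure $\Lambda_1$-module of dimension $n_1$ which is killed by $p^a$. There is an $i$ such that, for every $n_2$-hull and every $(n_2-1)$-hull $J$, all continuous $\Lambda_1$-linear maps $F_J(M)\to\mathfrak n^iN$ vanish.*

Proof: Let $I$ be the injective hull of $N$. It is a finite sum of $n_1$-hulls. By Cor. 3.2 and Cor. 5.3, $\mathrm{Hom}(N',I)$ is finite for all $N'\in\mathcal N_1$. So a single $i$ works for the modules $F_j(M)$ and for all their products. This covers the $n_2$-hulls and all $J$ for which $\theta$ is bijective. It remains to find an $i$ for each of the finitely many other $J$.

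Reduce $\theta$ modulo $p^a$. Let $\mathcal P$ be its target and $\mathcal Z\subseteq\mathcal P$ its image. We claim that every continuous $\psi:\mathcal Z\to N$ extends to a map $\mathcal P\to I$ which factors through a finite subproduct.

Indeed, $\mathcal P/\ker\psi$ is finitely generated. So $\psi$ extends to a continuous map from $\mathcal P$ to a finitely generated submodule of $I$. The restrictions of this map to the factors of $\mathcal P$ tend to zero. They lie in finite groups, so almost all of them vanish. This proves the claim.

Now suppose that there are nonzero maps $\psi_k:F_J(M)\to N$ which tend to zero. Almost all of them vanish on the kernel of $\theta\bmod p^a$, since this kernel lies in $\mathcal N_1$. So we may regard them as maps on $\mathcal Z$. After passing to a subsequence, the sums $\sum e_k\psi_k$ with $e_k\in\{0,1\}$ are pairwise distinct.

By the claim, all these sums factor through the image $\mathcal Z^0$ of $\mathcal Z$ in one countable subproduct $\mathcal P^0$. The claim also applies to $\mathcal Z^0\subseteq\mathcal P^0$, and it shows that there are only countably many continuous maps $\mathcal Z^0\to N$. This is a contradiction. ∎

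By Lemma 6.1 and Lemma 1.1.ii, there are an index $j$ and a nonzero map $\phi:F_j(M)\to L$, where $L$ is finitely generated and $p$-torsionfree, and $L/pL$ is pure of dimension $n_1$. Each $\chi\in L^\vee$ gives an element $\chi\phi$ of $F_j(M)^\vee$, that is, a $\Lambda_2$-linear map $f_\chi:M\to J_j$. Put
$$W_a=\sum_{p^a\chi=0}f_\chi(M)\subseteq J_j.$$

**Corollary 6.4:** *Each $W_a$ is finitely generated over $\Lambda_2$.*

Proof: Choose $i$ as in Prop. 6.3 for $N=L/p^aL$. Let $W'\subseteq W_a$ be the sum of the $f_\chi(M)$ over the finitely many $\chi\in(N/\mathfrak n^iN)^\vee$. It is finitely generated.

Let $J$ be an $n_2$-hull or an $(n_2-1)$-hull, and let $\ell:J_j\to J$ vanish on $W'$. The induced map $F_J(M)\to F_j(M)\to N$ has image in $\mathfrak n^iN$, so it is zero. This means that $\ell$ vanishes on $W_a$. Since $J$ is injective, all finitely generated submodules of $W_a/W'$ have dimension $\le n_2-2$. The nonzero finitely generated submodules of $W_a$ are pure of dimension $n_2$. Lemma 1.1.i applies. ∎

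## 7. Tensor products

**Theorem 7.1:** *Let $V$ be a quasi-simple representation of $G_1\times G_2$ of dimension $n_1+n_2$. There are representations $A$ of $G_1$ and $B$ of $G_2$, and an equivariant map $A\hat\otimes_KB\to V$, whose image has dimension $n_1+n_2$.*

Proof: We keep the notation of section 6, and put $A_0=L^d[1/p]$. Let $B_0$ be the Banach space of those continuous $H_1$-maps $A_0\to V$ whose $H_2$-orbit is continuous for the operator norm. The group $G_2$ acts on it.

The unit ball of $B_0$ modulo $p$ is a smooth representation of $H_2$. Its invariants embed into $\mathrm{Hom}_{\Lambda_1}(\bar M/\mathfrak m_2\bar M,L/pL)$, which is finite by Cor. 3.2 and Cor. 5.3. So $B_0$ is admissible.

The essential point is that $B_0$ is large. We have $pW_{a+1}=W_a$, and by Cor. 6.4 the $p$-torsionfree module $W=\varprojlim W_a$ is compact. The pairing
$$L^d\times M\to W,\qquad(x,\mu)\mapsto(f_{x/p^a}(\mu))_a$$
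is $H_1$-invariant and $\Lambda_2$-linear, and its values generate $W$ topologically. It defines an $H_2$-map from $W^d$ to the unit ball of $B_0$, which is injective modulo $p$. Hence the dual lattice of $B_0$ surjects onto every $W_a$. For large $a$ the module $W_a$ is nonzero, of dimension $n_2$. So $\dim B_0\ge n_2$.

Let $B\subseteq B_0$ be the subrepresentation dual to the top quotient in the dimension filtration. By Lemma 1.1.ii, its dual lattice embeds into a module $L_2$ with $L_2/pL_2$ pure of dimension $\ge n_2$. Let $A$ be the space of continuous $K$-linear $G_2$-maps $B\to V$ with norm continuous $H_1$-orbit. The argument used for $B_0$, with the two factors exchanged, shows that $A$ is an admissible representation of $G_1$.

The image of $A\hat\otimes_KB\to V$ contains that of the nonzero evaluation map $A_0\hat\otimes_{\mathbb Q_p}B\to V$. After scaling, the dual of the latter is a map $M\to L\hat\otimes L_2$ which is nonzero modulo $p$. A completed tensor product of pure modules over $\Omega_1$ and $\Omega_2$ is pure: embed both into their double duals and use the Künneth formula for Ext. So the image has dimension $n_1+n_2$. ∎

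The next result contains Theorem B, because an absolutely irreducible quasi-simple representation has only scalar endomorphisms, by Theorem C.

**Theorem 7.2:** *Let $V_1$ be an irreducible representation of $G_1$ with $\mathrm{End}_{G_1}(V_1)=K$, and let $V_2$ be an irreducible quasi-simple representation of $G_2$. Then $V_1\hat\otimes_KV_2$ is irreducible.*

Proof: Let $M_1,M_2$ be the dual lattices. A nonzero subrepresentation has a dual lattice $Q=(M_1\hat\otimes_oM_2)/R$. The module $Q/\mathfrak nQ$ is nonzero and lies in $\mathcal N_2$. Let $J$ be the hull of one of its critical subquotients of largest dimension, and put $F=F_J$. Then $F(Q)$ is nonzero and $p$-torsionfree, and it is finitely generated over $\Lambda_1$ by Cor. 5.3. The group $G_1$ acts on $F(Q)[1/p]$ by functoriality.

We have $F(M_1\hat\otimes_oM_2)=M_1\hat\otimes_oF(M_2)$, where $H_1$ acts trivially on $M_2$. Hence $F(Q)[1/p]$ is a finite sum of copies of the simple module $M_1[1/p]$. Project onto one of them. Since the endomorphisms of $V_1$ are scalars, we obtain a nonzero continuous linear form $\ell:F(M_2)\to o$ such that $1\otimes\ell$ kills the image of $F(R)$.

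Each $x$ in the unit ball of $V_1$ gives a contraction $c_x:R\to M_2$. It is $\Lambda_2$-linear and $\mathfrak n$-adically continuous, and $\ell\circ F(c_x)=0$. Suppose that $R\ne0$. Then the $c_x(R)$ span a nonzero $G_2$-stable submodule of $M_2[1/p]$. So the sum of finitely many of them contains some $p^aM_2$. It follows that $\ell$ kills $p^aF(M_2)$, which is absurd. ∎

Proof of Theorem A: By Cor. 3.2 we have $\dim V=n_1+n_2$. So Thm. 7.1 gives a nonzero map $A\hat\otimes B\to V$. Representations satisfy the descending chain condition. We may therefore shrink $A$ and $B$ until the map vanishes whenever either of them is replaced by a proper subrepresentation. The map then factors through $V_1\hat\otimes V_2$, for irreducible quotients $V_1$ of $A$ and $V_2$ of $B$.

Locally analytic vectors are dense. So there is a locally analytic $x\in V_1$ such that the map $x\otimes V_2\to V$ is nonzero, and hence injective. This map preserves locally analytic vectors. So $V_2$ is quasi-simple, and by symmetry so is $V_1$.

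By Theorem C the division algebras $\mathrm{End}_{G_i}(V_i)$ are finite dimensional. Over a finite extension of $K$ which splits them, each $V_i$ becomes a finite sum of absolutely irreducible representations. Replace $V_1$ and $V_2$ by summands on whose product the map is nonzero. By Thm. 7.2 the map is now an isomorphism.

Finally, as a representation of $G_i$, the space $V_1\hat\otimes V_2$ is a completed direct sum of copies of $V_i$. This gives the uniqueness. ∎

Induction on the number of factors, and induction on the multiplicity in Thm. 7.1, give the following.

**Corollary 7.3:** *Let $V$ be a quasi-simple representation of a product $G=G_1\times\dots\times G_r$ of reductive groups, for example a Hecke eigenspace in completed cohomology which has an infinitesimal character.*

*i. Every absolutely irreducible subquotient of $V$ of dimension $n(G)$ is, over a finite extension of $K$, a completed tensor product of absolutely irreducible representations of the $G_i$.*

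*ii. If $r=2$, then $V$ has a finite filtration in which every factor either has dimension $<n(G)$ or is a quotient of a completed tensor product of representations of $G_1$ and $G_2$.*

We expect Theorem A to hold without the hypothesis on the dimension. The difficulty lies in Prop. 6.3. In general the kernel of $\theta$ may have larger dimension than $N$, and Cor. 5.3 then says nothing about the maps between them.
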